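# The Łojasiewicz exponent is not a topological invariant: a counterexample to Teissier's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Teissier asked in 1977 whether the Łojasiewicz exponent of the gradient is constant in μ-constant families of isolated hypersurface singularities. We show that it is not, in every dimension $n\ge3$. The family
$$f_t=(z^2-y^3)^2+z^2(xy-tz)^2+(x^2-t^2y)^6+y^7$$
is topologically trivial with $\mu=167$, but its exponent is $11$ at $t=0$ and $13$ for small $t\neq0$. So neither the Łojasiewicz exponent nor the degree of $C^0$-sufficiency is a topological invariant. The jump can be by an arbitrarily large factor. Even the topological type and Teissier's sequence $\mu^*$ together do not determine the exponent.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$ be holomorphic with an isolated critical point. Its *Łojasiewicz exponent* is
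$$\mathcal L(f)=\inf\{\theta>0:\ |\nabla f(x)|\ge c|x|^\theta\text{ near }0\text{ for some }c>0\}.$$
A holomorphic family $(f_t)$ is *topologically trivial* if there is a germ of homeomorphism $(x,t)\mapsto(\Phi_t(x),t)$ with $\Phi_0=\mathrm{id}$, $\Phi_t(0)=0$ and $f_t\circ\Phi_t=f_0$. We settle two long-standing problems.

**Teissier's conjecture** ([Te, Question on p. 278]; see [Pł, Remark 2.6]). If the Milnor number $\mu(f_t)$ is constant, then so is $\mathcal L(f_t)$.

**The invariance problem** (see [BKO1], [BKO2]). If $f$ and $g$ are topologically right equivalent, is $\mathcal L(f)=\mathcal L(g)$?

### Previous results

- Both problems have a positive answer for $n=2$ (see [Te], [BKO2]).
- Teissier [Te] proved that $\mathcal L$ is constant in $\mu^*$-constant families. Here $\mu^*=(\mu^{(n)},\dots,\mu^{(1)})$, and $\mu^{(i)}$ is the least Milnor number of a restriction to an $i$-dimensional linear subspace.
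- Teissier also proved that $\mathcal L$ is lower semicontinuous in μ-constant families. Płoski [Pł] extended this to multiplicity-constant deformations of finite maps. For maps that are not gradients, jumps were known to occur.
- The conjecture holds for deformations of weighted homogeneous and semi-weighted-homogeneous singularities. This is due to Brzostowski [Br] and Abderrahmane [Ab], after work of Krasiński, Oleksik and Płoski [KOP] for $n=3$.
- For $n=3$, Brzostowski, Krasiński and Oleksik [BKO2] proved the conjecture for Newton non-degenerate families and for germs of multiplicity two.

The analogous conjecture for the multiplicity is true: μ-constant families are equimultiple, by Fernández de Bobadilla and Pełka [FP]. OpenAI has recently announced ambiently homeomorphic hypersurface germs of different multiplicities for $n\ge4$; see the account in [Sa]. Whatever their Łojasiewicz exponents, such pairs cannot lie in a μ-constant family, by [FP], and they do not concern $n=3$. We do not use them.

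### New results

**Theorem A.** Let $p\ge2$ and $d=2p(p+1)$. Let $D>d$ be an integer, and write $D=p\alpha+(p+1)\beta$ with integers $\alpha,\beta\ge0$. Put
$$f_t=(z^p-y^{p+1})^2+z^{2p-2}(xy-tz)^2+(x^p-t^py)^{2p+2}+y^\alpha z^\beta .$$
For small $t$, this is a topologically trivial family of isolated singularities, with
$$\mu(f_t)=(d-1)(4p^2-1)+D-d .$$
Its Łojasiewicz exponents are
$$\mathcal L(f_0)=\max\{d,\,D/p\}-1,\qquad \mathcal L(f_t)=D-1\quad(t\ne0).$$

The example in the abstract is the case $p=2$, $D=14$.

**Corollary.** Let $n\ge3$. For every rational $R>1$ there is a topologically trivial, μ-constant polynomial family on $(\mathbb C^n,0)$ with
$$\mathcal L(f_t)+1=R\,(\mathcal L(f_0)+1)\qquad\text{for small }t\neq0 .$$
So both problems have a negative answer for every $n\ge3$. The following numbers also fail to be constant in topologically trivial families:

- the degree of $C^0$-sufficiency;
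- the maximal polar quotient;
- the best exponent $\vartheta$ in the gradient inequality $|\nabla f|\ge c|f|^\vartheta$.

In view of Teissier's theorem on $\mu^*$-constant families, one might hope that the topological type together with $\mu^*$ determines $\mathcal L$. This also fails.

**Theorem B.** For every $r$ there is a topologically trivial polynomial family of isolated singularities on $(\mathbb C^3,0)$, with several parameters, that has the following property. Every neighbourhood of the origin of the parameter space contains $r$ members with the same $\mu^*$ and pairwise different Łojasiewicz exponents.

### The idea and related work

A related work is Bivià-Ausina's study [Bi] of Łojasiewicz exponents $\mathcal L_J$ relative to a diagonal ideal $J$, that is, relative to a system of weights. For weighted homogeneous maps, he shows that the mixed exponents relative to $J$ are governed by degrees and multiplicities, while the ordinary ones need not be [Bi, Corollary 4.4 and Remark 4.5]. He also computes relative exponents along orbits of the weighted $\mathbb C^*$-action lying in coordinate subspaces [Bi, proof of Theorem 6.7].

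A similar contrast appears here for gradients. In our families the exponent relative to $J$ is constant, and it is attained along a $\mathbb C^*$-orbit. The uniform estimate behind this constancy gives topological triviality. The ordinary exponent also depends on which coordinate subspaces contain the orbit. In Theorem A the orbit is
$$s\mapsto(ts,\,s^p,\,s^{p+1}),$$
and its order jumps from $1$ to $p$ at $t=0$.

The germs in Theorem A are weighted Lê–Yomdin singularities, whose Milnor numbers and equisingularity were studied in [ABLM]. Moving an orbit into a coordinate plane was suggested by Henry's μ-constant, non-equimultiple family of space curves (see [BG]). The trivializing vector field is the standard weighted form of Kuo's vector field [Ku], [DG]. We prove all the estimates we need directly.

## 2. Families with moving critical orbits

Fix positive integer weights $w_1\le\dots\le w_n$, and write $s\cdot x=(s^{w_1}x_1,\dots,s^{w_n}x_n)$. Put $M=w_1\cdots w_n$. The associated diagonal ideal and weighted radius are
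$$J=\langle x_1^{M/w_1},\dots,x_n^{M/w_n}\rangle,\qquad \rho(x)=\Big(\sum_i|x_i|^{2M/w_i}\Big)^{1/(2M)} .$$
The function $\rho$ is smooth away from $0$. It satisfies $\rho(s\cdot x)=|s|\rho(x)$ and $|x_i|\le\rho^{w_i}$.

The weighted norm of the gradient is
$$N_f=\Big(\sum_i\rho^{2w_i}|\partial_if|^2\Big)^{1/2}.$$
For $\rho\le1$ we have
$$N_f\le\rho^{w_1}|\nabla f|.\tag{1}$$
We write $A\lesssim B$ if $A\le CB$ for some constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

**Definition.** Consider a family
$$f_t=g_t+h_{1,t}+\dots+h_{r,t}$$
of polynomials whose coefficients are holomorphic in $t\in(\mathbb C^\nu,0)$. Suppose that $g_t$ is weighted homogeneous of degree $d\ge2w_n$, and that $h_{j,t}$ is weighted homogeneous of degree $D_j=d+k_j$ with $k_j\ge1$. The family is *admissible* if there are holomorphic maps $t\mapsto a_j(t)\in\mathbb C^n\setminus\{0\}$, for $1\le j\le r$, such that:

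- **(A1)** $\nabla g_t(a_j(t))=0$ for all $j$ and $t$.
- **(A2)** Every nonzero critical point of $g_0$ lies on one of the orbits $\mathbb C^*\cdot a_j(0)$. The Hessian of $g_0$ has rank $n-1$ at each $a_j(0)$.
- **(A3)** For all $j$ and $t$ we have $h_{j,t}(a_j(t))\ne0$, and $\nabla h_{l,t}(a_j(t))=0$ for $l\ne j$.

By Euler's identity, $g_t$ and the $h_{l,t}$ with $l\neq j$ also vanish at $a_j(t)$. Put
$$m_j(t)=\min\{w_i:\ \text{the $i$-th coordinate of }a_j(t)\text{ is nonzero}\}.$$

**Theorem C.** Let $(f_t)$ be admissible. For small $t$, it is a topologically trivial, μ-constant family of isolated singularities, and
$$\max_j\frac{D_j}{m_j(t)}\ \le\ \mathcal L(f_t)+1\ \le\ \max\Big\{\frac d{w_1},\ \max_j\frac{D_j}{m_j(t)}\Big\}.\tag{2}$$

Admissibility does not require $m_j(t)$ to be constant, and this is the source of the counterexamples. The rest of this section proves Theorem C.

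### 2.1. A uniform estimate relative to $J$

Let $H_j(t)$ be the Hessian matrix of $g_t$ at $a_j(t)$. Differentiating $\nabla g_t(s\cdot a_j(t))=0$ at $s=1$ shows that
$$\kappa_j(t)=(w_ia_{j,i}(t))_{i}\in\ker H_j(t).$$
By (A2) and semicontinuity of the rank, this vector spans the kernel for small $t$.

Choose an index $i_j$ with $a_{j,i_j}(0)\ne0$, and let $S_j=\{\eta\in\mathbb C^n:\eta_{i_j}=0\}$. Since $\kappa_j(0)\notin S_j$, we have, uniformly for small $t$,
$$|H_j(t)\eta|\gtrsim|\eta|\qquad(\eta\in S_j).\tag{3}$$

For small $\delta>0$ define the $\mathbb C^*$-invariant *tubes*
$$U_j(t)=\{s\cdot(a_j(t)+\eta):\ s\in\mathbb C^*,\ \eta\in S_j,\ |\eta|<\delta\}.$$
On a tube, $\rho\asymp|s|$. The map $(s,\eta,t)\mapsto(s\cdot(a_j(t)+\eta),t)$ is a local biholomorphism, because $a_{j,i_j}(t)\neq0$. Hence $\{(x,t):x\in U_j(t)\}$ is open.

**Lemma 1.** There are $\delta,\varepsilon>0$ such that the following hold for $|t|\le\varepsilon$ and $0<\rho(x)\le\varepsilon$, with constants independent of $x$ and $t$.

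(a) Outside the tubes, $N_{f_t}\gtrsim\rho^d$.

(b) At $x=s\cdot(a_j(t)+\eta)\in U_j(t)$,
$$N_{f_t}(x)\gtrsim|s|^d\big(|\eta|+|s|^{k_j}\big),\tag{4}$$
$$|s|^{D_j}\lesssim|x|\,|\nabla f_t(x)|+|s|^d|\eta|^2.\tag{5}$$

(c) Everywhere, $N_{f_t}\gtrsim\rho^{\max_jD_j}$, and $|\partial f_t/\partial t_b|\lesssim N_{f_t}$ for $1\le b\le\nu$.

Moreover, (A2) holds with $0$ replaced by any $t$ with $|t|\le\varepsilon$.

*Proof.* We begin with (b). Write $u=a_j(t)+\eta$ and $k=k_j$, and set
$$E=E(s,\eta)=\nabla g_t(u)+\sum_ls^{k_l}\nabla h_{l,t}(u).\tag{6}$$
By homogeneity,
$$\partial_if_t(s\cdot u)=s^{d-w_i}E_i ,\tag{7}$$
so $N_{f_t}(x)\asymp|s|^d|E|$.

Taylor's formula, (A1) and (A3) give
$$E=H_j(t)\eta+O\big(|\eta|^2+|s||\eta|+|s|^k\big).$$
For small $\eta$ and $s$, (3) therefore yields
$$|\eta|\lesssim|E|+|s|^k.\tag{8}$$

Euler's identity gives
$$\sum_iw_iu_iE_i=d\,g_t(u)+\sum_lD_ls^{k_l}h_{l,t}(u)=D_js^kh_{j,t}(u)+O(|\eta|^2).$$
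Since $|h_{j,t}(u)|\gtrsim1$ for small $\eta$ and $t$, we obtain
$$|s|^k\lesssim\Big|\sum_iw_iu_iE_i\Big|+|\eta|^2.\tag{9}$$
By (7), $s^d\sum w_iu_iE_i=\sum w_ix_i\partial_if_t(x)$. So multiplying (9) by $|s|^d$ proves (5).

Inequalities (8) and (9) also give $|\eta|+|s|^k\lesssim|E|+|\eta|^2$. The constant does not grow when $\delta$ shrinks, so for small $\delta$ the term $|\eta|^2$ can be absorbed on the left. This proves (4). We fix such a $\delta<1$, small enough that also $|\nabla g_t(u)|\gtrsim|\eta|$.

(a) For a small $\varepsilon_0>0$, consider the compact set
$$\{(u,t):\ \rho(u)=1,\ |t|\le\varepsilon_0,\ u\notin\textstyle\bigcup_jU_j(t)\}.$$
By (A2), $\nabla g_t(u)$ does not vanish on its slice $t=0$. Hence $|\nabla g_t(u)|\gtrsim1$ on its part $|t|\le\varepsilon$, for small $\varepsilon$. For $x=\rho\cdot u$ outside the tubes,
$$\rho^{w_i}\partial_if_t(x)=\rho^d\big(\partial_ig_t(u)+O(\rho)\big).$$
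This proves (a).

We have shown that $\nabla g_t$ has no nonzero zeros outside the tubes, and that inside them it vanishes only where $\eta=0$. Together with the description of $\ker H_j(t)$, this proves the last assertion of the lemma.

(c) The first inequality follows from (a) and (4). Outside the tubes, $|\partial f_t/\partial t_b|\lesssim\rho^d\lesssim N_{f_t}$.

For the tubes, differentiate the identity $g_t(a_j(t))=0$ with respect to $t_b$ and use (A1). This shows that $\partial g_t/\partial t_b$ vanishes at $a_j(t)$. In the same way, $\partial h_{l,t}/\partial t_b$ vanishes at $a_j(t)$ for $l\ne j$. These derivatives are weighted homogeneous of degrees $d$ and $D_l$. Hence on $U_j(t)$,
$$|\partial f_t/\partial t_b|\lesssim|s|^d\big(|\eta|+|s|^{k_j}\big)\lesssim N_{f_t}.\qquad\blacksquare$$

### 2.2. Constancy of μ and topological triviality

By Lemma 1(c), the origin is the only zero of $\nabla f_t$ in $\{\rho\le\varepsilon\}$, for all $|t|\le\varepsilon$. So $\mu(f_t)$ is the degree of $\nabla f_t/|\nabla f_t|$ on the fixed sphere $\{\rho=\varepsilon\}$. This degree does not depend on $t$.

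For $|t|<\varepsilon$ put $F(x,\tau)=f_{\tau t}(x)$, with $\tau\in[0,1]$. On $0<\rho<\varepsilon$ define a time-dependent vector field by
$$V_i=-\frac{\partial F}{\partial\tau}\cdot\frac{\rho^{2w_i}\,\overline{\partial_iF}}{N_{f_{\tau t}}^2}.$$
It is smooth in $(x,\tau,t)$ and satisfies $\partial_\tau F+\sum_iV_i\,\partial_iF=0$. Thus $F$ is constant along the solutions of $dx/d\tau=V$.

Lemma 1(c) gives $|V_i|\lesssim\rho^{w_i}$, and homogeneity gives $|\partial\rho/\partial x_i|\lesssim\rho^{1-w_i}$. Along a solution we therefore have $|d\rho/d\tau|\le C\rho$, with $C$ independent of $t$. Hence
$$e^{-C}\rho(x(0))\le\rho(x(\tau))\le e^{C}\rho(x(0)).\tag{10}$$
So every solution with $0<\rho(x(0))<e^{-C}\varepsilon$ exists on all of $[0,1]$.

Let $\Phi_t$ be the time-one map, and set $\Phi_t(0)=0$. By (10), $\Phi_t(x)$ is jointly continuous in $(x,t)$, including at $x=0$. The backward flow obeys the same estimate and gives a continuous inverse. Finally, $\Phi_0=\mathrm{id}$ and $f_t\circ\Phi_t=f_0$. The family is therefore topologically trivial.

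### 2.3. The upper bound in (2)

Fix $t$ and write $f=f_t$. From now on, constants may depend on $t$. Let $q\ge2$ be the right-hand side of (2). We show that $|\nabla f|\gtrsim|x|^{q-1}$ near $0$.

Outside the tubes, (1) and Lemma 1(a) give $|\nabla f|\gtrsim\rho^{d-w_1}$. Since $|x|\lesssim\rho^{w_1}$, we get
$$|\nabla f|\gtrsim|x|^{d/w_1-1}\gtrsim|x|^{q-1}.$$

Now let $x=s\cdot(a_j(t)+\eta)\in U_j(t)$ with $s$ small, and put $m=m_j(t)$. By the definition of $m$,
$$|x|\lesssim|s|^m+|s|^{w_1}|\eta| .$$
By (1) and (4),
$$|\nabla f|\gtrsim|s|^{d-w_1}|\eta|.\tag{11}$$

*Case 1: $|s|^{w_1}|\eta|\ge|s|^m$.* Then $|x|\lesssim|s|^{w_1}|\eta|$. Since $|\eta|<1$ and $d/w_1-1\ge1$, inequality (11) gives
$$|\nabla f|\gtrsim\big(|s|^{w_1}|\eta|\big)^{d/w_1-1}\gtrsim|x|^{q-1}.$$

*Case 2: $|s|^{w_1}|\eta|<|s|^m$.* Then $|x|\lesssim|s|^m$. By (11),
$$|s|^d|\eta|^2=\big(|s|^{w_1}|\eta|\big)\big(|s|^{d-w_1}|\eta|\big)\lesssim|s|^m|\nabla f| .$$
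So (5) gives $|s|^{D_j}\lesssim|s|^m|\nabla f|$. Since $D_j\le mq$,
$$|\nabla f|\gtrsim|s|^{D_j-m}\ge|s|^{m(q-1)}\gtrsim|x|^{q-1}.$$

### 2.4. The lower bound in (2)

Fix $t$ and $j$, and write $a=a_j(t)$, $m=m_j(t)$ and $k=k_j$. Choose an index $\ell$ with $a_\ell\ne0$ and $w_\ell=m$. It may differ from $i_j$.

The hyperplane $\{\eta_\ell=0\}$ is complementary to the kernel of the symmetric matrix $H_j(t)$. So the matrix obtained from $H_j(t)$ by deleting row and column $\ell$ is invertible.

Define $E(s,\eta)$ by (6), now for $\eta$ in this hyperplane. By the implicit function theorem, the equations
$$E_i(s,\eta)=0\qquad(i\ne\ell)$$
have a holomorphic solution $\eta(s)$ with $\eta(0)=0$. Since $E(s,0)=s^k\nabla h_{j,t}(a)$, we have $\eta(s)=O(s^k)$. Hence also $E_\ell(s,\eta(s))=O(s^k)$.

Consider the arc $\gamma(s)=s\cdot(a+\eta(s))$. By (7),
$$|\nabla f_t(\gamma(s))|=|s|^{d-m}\,|E_\ell(s,\eta(s))|\lesssim|s|^{D_j-m}.$$
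On the other hand, $|\gamma(s)|\ge|a_\ell||s|^m$. Therefore $\mathcal L(f_t)\ge D_j/m-1$. This completes the proof of Theorem C. $\blacksquare$

**Remark.** Consider the weighted Jacobian ideal $I_t=\sum_iJ^{w_i}\langle\partial_if_t\rangle^M$. Its generators have norm $\asymp N_{f_t}^M$, and those of $J$ have norm $\rho^M$. Along the $j$-th orbit, $N_{f_t}\asymp\rho^{D_j}$. In the notation of [Bi], Lemma 1(c) therefore says that
$$\mathcal L_J(I_t)=\max_jD_j\qquad\text{for all small }t .$$
The exponent relative to $J$ is thus constant. The jump appears only on passing from $J$ to the maximal ideal.

## 3. The counterexamples

In both constructions, condition (A2) comes from the following lemma.

**Lemma 2.** Let
$$G=(z^b-y^c)^2+x^2y^kz^l+x^d$$
be weighted homogeneous for some positive weights, where $b,c\ge2$, $k,l\ge1$ and $d>2$. Then the critical set of $G$ is the curve $\{x=0,\ z^b=y^c\}$. At each nonzero point of this curve the Hessian of $G$ has rank $2$.

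*Proof.* Put $A=z^b-y^c$. On $x=0$ we have
$$\nabla G=(0,\,-2cy^{c-1}A,\,2bz^{b-1}A),$$
which vanishes exactly when $A=0$. If $x\ne0$ and $yz=0$, then $\partial_xG=dx^{d-1}\ne0$.

Suppose there is a critical point with $xyz\ne0$. Put $X=x^d$, $Y=y^c$, $Z=z^b$ and $P=x^2y^kz^l$. Put also
$$\lambda_1=\frac2d,\qquad\lambda_2=\frac k{2c},\qquad\lambda_3=\frac l{2b}.$$
Weighted homogeneity gives $\lambda_1+\lambda_2+\lambda_3=1$, and by definition
$$|P|=|X|^{\lambda_1}\,|Y^2|^{\lambda_2}\,|Z^2|^{\lambda_3}.\tag{12}$$

The equations $x\partial_xG=y\partial_yG=z\partial_zG=0$ read
$$X=-\lambda_1P,\qquad Y(Z-Y)=\lambda_2P,\qquad Z(Z-Y)=-\lambda_3P .$$
The last two give $(Z-Y)^2=-(\lambda_2+\lambda_3)P$, and then
$$Y^2=-\frac{\lambda_2^2}{\lambda_2+\lambda_3}P,\qquad Z^2=-\frac{\lambda_3^2}{\lambda_2+\lambda_3}P .$$
So $|X|$, $|Y^2|$ and $|Z^2|$ are all smaller than $|P|$. This contradicts (12).

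At a nonzero point of $\{x=A=0\}$ we have $yz\ne0$. There $x$ and $A$ are part of a local coordinate system, and $G=A^2+x^2\cdot(\text{unit})$. So the Hessian has rank $2$. $\blacksquare$

### Proof of Theorem A

Use the weights $(1,p,p+1)$, and write $f_t=g_t+h$ with $h=y^\alpha z^\beta$. Then $g_t$ has degree $d$ and $h$ has degree $D$. Put $a(t)=(t,1,1)$.

*Admissibility.* The polynomials $z^p-y^{p+1}$, $xy-tz$ and $x^p-t^py$ vanish at $a(t)$. Each occurs in $g_t$ to a power at least two, so (A1) holds. Lemma 2 applies to
$$g_0=(z^p-y^{p+1})^2+x^2y^2z^{2p-2}+x^d .$$
The nonzero points of its critical curve form the single orbit of $(0,1,1)$, so (A2) holds. Finally $h(a(t))=1$, so (A3) holds.

By Theorem C, the family is topologically trivial and μ-constant.

*The exponents.* For $t\ne0$ we have $m(t)=1$. Since $D>d$, both sides of (2) equal $D$. Thus $\mathcal L(f_t)=D-1$.

For $t=0$ we have $m(0)=p$, so (2) gives
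$$D/p\le\mathcal L(f_0)+1\le\max\{d,D/p\}.$$
Also $\nabla f_0(x,0,0)=(dx^{d-1},0,0)$, so $\mathcal L(f_0)+1\ge d$. Thus $\mathcal L(f_0)+1=\max\{d,D/p\}$.

*The value of μ.* This is a case of the weighted Lê–Yomdin formula (cf. [ABLM]). It is not needed for the counterexample, but we include a proof.

Fix a small $t\ne0$ and consider
$$g_t+(1-\lambda)h+\lambda t^{-D}x^D,\qquad\lambda\in\mathbb C .$$
The part of degree $D$ takes the value $1$ at $a(t)$. By the last assertion of Lemma 1, this family in $\lambda$ is admissible around every point of $\mathbb C$. So its Milnor number is constant, and $\mu(f_t)=\mu(\tilde f)$ for $\tilde f=g_t+t^{-D}x^D$.

Since $\tilde f$ has an isolated critical point, $\Gamma=\{\partial_yg_t=\partial_zg_t=0\}$ is a complete intersection curve. The number $\mu(\tilde f)$ is its intersection number at $0$ with
$$\partial_x\tilde f=\partial_xg_t+Dt^{-D}x^{D-1}.$$

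Each component $C$ of $\Gamma$ is the closure of an orbit. Let $n_C$ be its multiplicity in $\Gamma$, and let $e_C$ be the order of the stabilizer of that orbit. A weighted homogeneous polynomial of degree $e$ that does not vanish on $C$ has intersection number $e/e_C$ with $C$.

The weighted Bézout formula says that three weighted homogeneous polynomials with an isolated common zero generate an ideal of colength equal to the product of their degrees divided by the product of the weights. Applied to $\partial_yg_t$, $\partial_zg_t$ and a generic linear combination of the generators of $J$, it gives
$$\sum_C\frac{n_C}{e_C}=\frac{(d-p)(d-p-1)}{p(p+1)}=4p^2-1 .$$

The critical curve $C_0=\{(ts,s^p,s^{p+1})\}$ has $e_{C_0}=1$. It also has $n_{C_0}=1$, because the $(y,z)$-block of the Hessian at $a(t)$ is invertible (§2.4). On $C_0$ the polynomial $\partial_xg_t$ vanishes, so $C_0$ contributes $D-1$.

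On any other component, $\partial_xg_t$ does not vanish identically, and it is the term of lowest degree in $\partial_x\tilde f$. Such a component contributes $(d-1)n_C/e_C$. Therefore
$$\mu(f_t)=(D-1)+(d-1)(4p^2-2)=(d-1)(4p^2-1)+D-d.\qquad\blacksquare$$

### Proof of the Corollary

Given $R$, choose an integer $p\ge R$ divisible by the denominator of $R$, and put $D=Rd$. Every integer at least $p(p-1)$ is a nonnegative integer combination of $p$ and $p+1$, so Theorem A applies. It gives $\mathcal L(f_0)+1=d$ and $\mathcal L(f_t)+1=Rd$ for small $t\neq0$.

For $n>3$, add $x_4^2+\dots+x_n^2$. This preserves μ and topological triviality. It also preserves $\mathcal L$. Indeed, the new gradient has norm $\asymp|\nabla f_t|+|(x_4,\dots,x_n)|$, and $\mathcal L(f_t)\ge1$.

For an isolated singularity, the following formulas are known [Te]:

- the degree of $C^0$-sufficiency is $\lfloor\mathcal L\rfloor+1$;
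- the maximal polar quotient is $\mathcal L+1$;
- the gradient exponent is $\vartheta=\mathcal L/(\mathcal L+1)$.

In our families $\mathcal L(f_0)$ and $\mathcal L(f_t)$ are different integers, so all three numbers jump. $\blacksquare$

### Proof of Theorem B

We may assume that $r\ge3$ is odd. Use the weights $(1,2,3)$. Put $\zeta=e^{2\pi i/r}$, $d=12r$ and $K=(6r-1)(12r-1)$. For $1\le j\le r$ let
$$Q_j(y,z)=\frac1r\sum_{k=0}^{r-1}(\zeta^{-j}z)^{2k}\,y^{3(r-k)} .$$
This polynomial has weighted degree $6r$. Since $r$ is odd, $Q_j(1,\zeta^l)$ equals $1$ for $l=j$ and $0$ for the other $l\in\{1,\dots,r\}$.

For $t=(t_1,\dots,t_r)$ define
$$g_t=(z^{2r}-y^{3r})^2+\Big(xy^{(3r-1)/2}z^r-\sum_jt_jQ_j\Big)^2+\prod_j(x^2-t_j^2y)^6,$$
$$h_j=y^{K+j}Q_j^2,\qquad f_t=g_t+\sum_jh_j,\qquad a_j(t)=(t_j,1,\zeta^j).$$
Then $g_t$ has degree $d$, and $h_j$ has degree $D_j=d+2K+2j$.

*Admissibility.* Each of the three summands of $g_t$ is the square of a polynomial vanishing at $a_j(t)$, which gives (A1). The values of the $Q_j$ give (A3).

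By Lemma 2, the critical set of
$$g_0=(z^{2r}-y^{3r})^2+x^2y^{3r-1}z^{2r}+x^{12r}$$
is $\{x=0,\ z^{2r}=y^{3r}\}$, and the Hessian has rank $2$ at its nonzero points. Each such point lies on the orbit of some $(0,1,\pm\zeta^j)$. Since $(-1)\cdot(0,1,z)=(0,1,-z)$, condition (A2) holds.

By Theorem C, the family is topologically trivial and μ-constant.

*The exponents.* Let $\tau\ne0$ be small. Let $t^{(j)}$ be the parameter whose $j$-th coordinate is $\tau$ and whose other coordinates are zero. Then $m_j(t^{(j)})=1$, and $m_l(t^{(j)})=2$ for $l\ne j$. We have $D_j>d$ and $D_j>D_l/2$ for all $l$. So (2) gives
$$\mathcal L(f_{t^{(j)}})=D_j-1\qquad(1\le j\le r).$$
These $r$ numbers are pairwise different.

*The sequences $\mu^*$.* We already know that $\mu^{(3)}=\mu$ is constant.

Every monomial of $f_t$ has weighted degree at least $12r$, hence ordinary degree at least $4r$. The monomial $z^{4r}$ has coefficient $1$. So $\mu^{(1)}(f_t)=4r-1$ for all $t$.

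It remains to treat $\mu^{(2)}$. The restriction $g_0|_{z=0}=y^{6r}+x^{12r}$ has Milnor number $K$. By upper semicontinuity of the Milnor number, for small $t$,
$$\mu^{(2)}(g_t):=\min_\Pi\mu(g_t|_\Pi)\le K,$$
where $\Pi$ runs over the planes through $0$.

A germ with Milnor number at most $K$ is $(K+1)$-determined for right equivalence [GLS, Chapter I, §2.2], and $f_t-g_t$ has order at least $K+2$. Therefore $\mu(f_t|_\Pi)=\mu(g_t|_\Pi)$ whenever one of the two is at most $K$. Hence $\mu^{(2)}(f_t)=\mu^{(2)}(g_t)$.

Finally, $Q_j(y,\zeta z)=Q_{j-1}(y,z)$, with indices taken modulo $r$. It follows that
$$g_{t^{(j)}}(x,y,\zeta z)=g_{t^{(j-1)}}(x,y,z).$$
So the germs $g_{t^{(j)}}$ differ only by linear changes of coordinates, and they have the same $\mu^{(2)}$. The $r$ germs $f_{t^{(j)}}$ therefore have the same $\mu^*$. $\blacksquare$
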